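\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\intvl}{\mathrm{I}}
\newcommand{\crcle}{\mathbb{S}^1}
\newcommand{\Sphere}{\mathbb{S}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ms}{MS}
\DeclareMathOperator{\cx}{C}

\begin{document}
\title{On the complexes that are Kakimizu complexes of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which simplicial complexes, finite or infinite, occur as the Kakimizu complex of a knot in the 3--sphere. They are the complexes formed by non-crossing matchings of a periodic family of punctured polygons and half-planes, subject to finitely many difference inequalities. We deduce that the valence of a vertex is either infinite or bounded in terms of the dimension alone, and that every such complex is a product of a Euclidean space with complexes of finite diameter. We also list the trees that occur.
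\end{abstract}

\section{Introduction}

A knot $K$ in $\Sphere$ can bound many Seifert surfaces of minimal genus. They are organised by the Kakimizu complex.

\begin{definition}[\cite{Ka92}, \cite{PS}]
$\ms(K)$ is the flag simplicial complex with one vertex for each isotopy class of minimal genus Seifert surfaces in the exterior of $K$, and one edge for each pair of distinct classes that have disjoint representatives.
\end{definition}

Several properties are known to hold for all of these complexes.

\begin{theorem}[\cite{PS}, \cite{JPW}, \cite{AZ}]
For any knot $K$, the complex $\ms(K)$ is contractible, it is quasi-isometric to some $\Z^n$, and its maximal simplices all have the same dimension.
\end{theorem}

The complex is finite unless $K$ is a satellite. For satellites it can have infinite diameter \cite{Ka92}, and Banks found that it can also be infinite near a single vertex.

\begin{theorem}[\cite{Ba11}]\label{banksthm}
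There is a knot $K$ such that some vertex of $\ms(K)$ has infinitely many neighbours.
\end{theorem}

The complex has been computed for a number of families. These include prime knots with at most ten crossings \cite{Ka05}, special arborescent links \cite{Sa}, special alternating links (announced by Hirasawa--Sakuma and proved in \cite{BaAlt}) and hyperbolic knots of genus one \cite{VS}. Its behaviour under connected sum is described in \cite{Ba13}. Behind all of this work lies the question of which complexes can occur. We answer it for arbitrary knots. The answer uses the following two-dimensional objects.

\begin{definition}
A \textit{finite polygon} is a disc with finitely many punctures (possibly none), whose boundary is divided by $2n\geq 2$ \textit{corners} into \textit{sides} that are alternately \textit{lower} and \textit{upper}. The unpunctured bigon is excluded. A \textit{fan} is the upper half-plane, with a corner at each integer and one further corner $\infty$; its sides $[j,j+1]$ are alternately lower and upper. A \textit{polygon} is a finite polygon or a fan.

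A \textit{matching} of a disjoint union of polygons is an isotopy class of disjoint arcs that avoid the punctures and join all the corners in pairs. \textit{Shade} the complementary regions that contain lower sides. Write $x\leq y$ if the shaded part of $x$ can be isotoped into that of $y$. For a side $s$, write $s\in x$ if some arc of $x$ is isotopic to $s$. A \textit{cell} is an unpunctured quadrilateral or a once-punctured bigon. If $x\leq y$ and the region between them is one cell, then $y$ is obtained from $x$ by a \textit{move}.
\end{definition}

Throughout, $t$ denotes an upper side and $b$ a lower side.

\begin{definition}
A \textit{diagram} $D$ consists of the following.
\begin{itemize}
\item A non-empty disjoint union $\Delta$ of polygons, and an automorphism $\tau$ of $\Delta$ with finitely many orbits of polygons. Each finite polygon has trivial stabiliser. The stabiliser of each fan is generated by a positive power of $\tau$ that translates it to the right.
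\item A partition of the orbits of polygons into \textit{blocks}.
\item For each orbit of upper sides and each orbit of lower sides in the same block, one orbit of pairs $(t,b)$ taken from them. These pairs are called \textit{arrows} and written $t\to b$. No arrow joins adjacent sides.
\end{itemize}
A \textit{configuration} is a matching $x$ of $\Delta$ such that, for all $t$ and $b$, we have $\tau^{-k}t\in x$ and $\tau^kb\in x$ when $k$ is large. It \textit{obeys} a pair $(t,b)$ if $t\in x$ or $b\in x$. A \textit{state} is a configuration $x$ that obeys every arrow and satisfies $x\leq\tau x$. Call $D$ \textit{admissible} if some state $x$ is joined to $\tau x$ by a sequence of moves through states.

The flag complex $\cx(D)$ has the $\tau$--orbits of states as its vertices. Two vertices are adjacent if they have representatives with $x<y<\tau x$.
\end{definition}

A diagram is specified by a finite list of integers. Our main result is the following.

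\begin{theorem}\label{mainthm}
A simplicial complex is isomorphic to $\ms(K)$ for some knot $K$ in $\Sphere$ if and only if it is isomorphic to $\cx(D)$ for some admissible diagram $D$.
\end{theorem}

Three features of a diagram are due to companion tori. Having several blocks gives infinite diameter. Having several punctures in a polygon is the source of local infiniteness: the trefoil exterior in Banks's example lies over a twice-punctured bigon. Fans come from companions with non-zero winding number, and they give finite complexes that no hyperbolic knot has (Remark \ref{fanremark}).

We draw three consequences. The first shows that there is a gap between finite valence and the behaviour in Theorem \ref{banksthm}.

\begin{restatable}{corollary}{gapcor}\label{gapcorollary}
Suppose $\ms(K)$ has dimension $d$. A vertex with more than $\binom{2d+2}{d+1}-2$ neighbours has infinitely many, and this bound is sharp for each $d$. In particular, if $\widehat{\mathit{HFK}}(K,g(K))$ has rank $r$, then a vertex with at least $r^2$ neighbours has infinitely many.
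\end{restatable}

The second replaces the quasi-isometry of \cite{JPW} by an exact splitting.

\begin{restatable}{corollary}{splitcor}\label{splitcorollary}
For any knot $K$ there are knots $K_0,\ldots,K_n$, whose Kakimizu complexes have finite diameter, such that $\ms(K)\cong\ms(K_0\#\cdots\#K_n)$ and this complex is homeomorphic to $\R^n\times\ms(K_0)\times\cdots\times\ms(K_n)$.
\end{restatable}

In the third, a \textit{leg} of a tree is the path from a leaf to the nearest branch point.

\begin{restatable}{corollary}{treecor}\label{treecorollary}
A tree is the Kakimizu complex of a knot if and only if it is one of the following.
\begin{itemize}
\item A finite tree with at most three leaves.
\item A finite tree with four leaves, whose two shortest legs have equal length.
\item The bi-infinite line.
\item A countably infinite union of legs of one finite length, joined at a single vertex.
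\end{itemize}
\end{restatable}

Section \ref{matchingsection} contains two combinatorial lemmas. In Sections \ref{coversection} and \ref{diagramsection} we construct the diagram of a knot, and in Section \ref{knotsection} we construct a knot from a diagram. The corollaries are proved in Section \ref{consequencesection}.

Cutting and pasting in the infinite cyclic cover is the method of Kakimizu \cite{Ka92} and Przytycki--Schultens \cite{PS}, and lattice properties of the resulting order were used by Haettel \cite{Hae}. The closest earlier work is that of Agol and Zhang \cite{AZ}. Our `pieces' are their guts. They showed that the guts do not depend on the choice of a maximal simplex, isolated the role of the solid torus with four sutures, and suggested that reordering the guts should reveal the structure of $\ms(K)$. The lattices of matchings that appear below include those of Kreweras \cite{Kr}, Reiner \cite{Re} and Bessis \cite{Be}. The `adapted' surfaces of Section \ref{knotsection} are modelled on surfaces carried by a branched surface together with annuli in tubes, as in \cite{La}.

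\section{Matchings}\label{matchingsection}

All the arcs in a polygon can be put in minimal position at once, for example by making them geodesic. Then $x\leq y$ means that the shaded parts are nested. It follows that the configurations form a lattice. To find $x\wedge y$, intersect the shaded parts and discard the components that contain no side. To find $x\vee y$, do the same with the unshaded parts.

If $x\leq y$, the region between them is a finite union of finite polygons, and the interval $[x,y]$ is the product of their lattices of matchings. Every maximal chain in it is a sequence of moves. A polygon with $2n$ sides and $k$ punctures accounts for $n-1+k$ moves; call this its \textit{rank}. For any configurations $x,y$ we have $\tau^{-k}x\leq y\leq\tau^kx$ when $k$ is large.

The condition $b\in x$ passes to smaller configurations. The condition $t\in x$ passes to larger ones, and to meets. Hence the configurations that obey a given pair are closed under meets, and so are the states.

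If $x\leq\tau x$, define the \textit{heights} $h_x(s)\in\Z$ by
\[
\tau^kt\in x\iff k<h_x(t),\qquad\qquad \tau^kb\in x\iff k\geq h_x(b).
\]
Then $x$ obeys the whole orbit of $(t,\tau^jb)$ exactly when $h_x(b)-h_x(t)\leq j$.

\begin{lemma}\label{walklemma}
In a lattice with an automorphism $\tau$, suppose that $x\leq\tau x$, $y\leq\tau y$ and $x\leq y\leq\tau^nx$. Then $y_k=y\wedge\tau^kx$ satisfies $y_0=x$, $y_n=y$ and $y_k\leq y_{k+1}\leq\tau y_k$. Every $z\in[y_k,\tau y_k]$ satisfies $z\leq\tau z$.
\end{lemma}
\begin{proof}
We have $\tau y_k=\tau y\wedge\tau^{k+1}x\geq y_{k+1}$, and $z\leq\tau y_k\leq\tau z$.
\end{proof}

Let $\mathcal A$ be a set of pairs $(t,b)$. A move from $x$ to $z$ is \textit{free} if $t\in x$ whenever $(t,b)\in\mathcal A$, $b\in x$ and $b\notin z$. A free move preserves obedience to $\mathcal A$. A \textit{clock} for $\mathcal A$ is a real function $\theta$ on the sides such that $\theta(t)<\theta(b)$ for $(t,b)\in\mathcal A$, and $\theta(b)\leq\theta(t)$ whenever $b$ and $t$ are adjacent.

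\begin{lemma}\label{freelemma}
Suppose $\mathcal A$ has a clock, and $x<y$ are configurations that obey $\mathcal A$. Then there is a free move from $x$ to some $z\leq y$.
\end{lemma}
\begin{proof}
If a move to $z\leq y$ fails to be free because of a pair $(t',b)$, then $b\notin y$, so $t'$ is in $y$ but not in $x$. We may therefore assume that there are such upper sides. There are finitely many; let $t$ be one with $\theta(t)$ least. If the corners of $t$ lie on different arcs of $x$, shade a quadrilateral along $t$ that joins these arcs. If they lie on the same arc, shade a once-punctured bigon between this arc and $t$. In either case the result is at most $y$, and any lower side $b$ that is lost is adjacent to $t$. If $(t',b)\in\mathcal A$ then $t'\in y$ and $\theta(t')<\theta(b)\leq\theta(t)$, so $t'\in x$.
\end{proof}

An admissible diagram has a sequence of moves through states $x_i$, for $i\in\Z$, with $x_{i+m}=\tau x_i$. Each side belongs to the cell of exactly one of these moves. The index of that move is a clock for the arrows, because an upper and a lower side of the same cell are adjacent. By the two lemmas, any states $x\leq y$ are joined by free moves through states.

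\section{Surfaces in the infinite cyclic cover}\label{coversection}

If $K$ is fibred then $\ms(K)$ is a point. So is $\cx(D)$ when $\Delta$ is one orbit of once-punctured bigons. In this section and the next we therefore fix a non-fibred knot $K$, of genus $g$ and with exterior $M$. Let $Y$ be the infinite cyclic cover of $M$, and let $\tau$ generate the covering group. We picture $\tau$ as moving $Y$ upwards. Since $H_2(Y;\Z/2)=0$, every closed surface in $Y$ bounds a compact region.

\begin{proposition}\label{knotfacts}
Let $J$ be a non-trivial knot, with exterior $E$ and longitude $\lambda$.
\begin{enumerate}
\item[(a)] An element of $\pi_1(E)$ that commutes with $\lambda$ and has linking number $0$ with $J$ is a power of $\lambda$.
\item[(b)] Let $S$ be a compact oriented surface without sphere or disc components. Suppose it is mapped to $E$ so that its boundary curves go to longitudes and it represents $w\geq1$ times a generator of $H_2(E,\partial E)$. Then $-\chi(S)\geq w(2g(J)-1)$. If equality holds and no component of $S$ is an annulus, then $|\partial S|=w$.
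\end{enumerate}
\end{proposition}
\begin{proof}
By \cite{JS}, the centraliser of $\lambda$ is $\pi_1(\partial E)$ unless $\lambda$ is the fibre of a Seifert fibred JSJ piece containing $\partial E$. Such a fibre is a meridian or has non-zero integral slope. This gives (a).

The inequality in (b) holds because the singular norm agrees with the Thurston norm (\cite{Ga1} Corollary 6.18). Suppose equality holds and there are no annuli. Cap off $S$ in the $0$--surgery on $J$. This manifold is irreducible, and a generator of its second homology has norm $2g(J)-2$ (\cite{Ga3} Corollary 8.3). No component becomes a sphere, since that component would be null-homologous and deleting it would contradict the inequality. Thus $-\chi(S)-|\partial S|\geq w(2g(J)-2)$, and so $|\partial S|\leq w$.
\end{proof}

\begin{definition}
A \textit{level surface} is a connected orientable surface of genus $g$, properly embedded in $Y$, whose boundary is one core curve of the annulus $\partial Y$. It separates the two ends of $Y$. Let $\Lambda$ be the set of isotopy classes of level surfaces. Write $R\leq S$ if $R$ can be isotoped to lie below $S$, and write $X(R,S)$ for the region between them.
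\end{definition}

By Proposition \ref{knotfacts}(b), an orientable surface in $Y$ with the same boundary, no sphere components and $\chi\geq1-2g$ consists of a level surface and tori. In particular, level surfaces are incompressible. We use the standard facts that disjoint isotopic incompressible surfaces are parallel, that incompressible surfaces in products are standard \cite{Wa}, and that two such surfaces that meet, but can be isotoped apart, bound a product region (\cite{Sa} Proposition 4.8(2); see also \cite{PS} Section 3).

For transverse level surfaces $S,S'$, the \textit{lower envelope} is the frontier of the set of points below both. The \textit{upper envelope} is defined similarly.

\begin{lemma}\label{latticelemma}
$\Lambda$ is a lattice, and the chains in any interval have bounded length. If $S$ and $S'$ bound no product region, their lower envelope consists of $S\wedge S'$ and tori, and their upper envelope consists of $S\vee S'$ and tori.
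\end{lemma}
\begin{proof}
The facts above show that $\leq$ is a partial order, and Haken finiteness bounds the chains. Suppose $S$ and $S'$ bound no product region. The curves of $S\cap S'$ are then essential, so the two envelopes contain no spheres. Their total Euler characteristic is $2(1-2g)$, so each consists of a level surface and tori.

Let $T<S,S'$, and place $T$ below $S$. If $T$ meets $S'$, they bound a product region. The surface $S$ misses this region, since otherwise an innermost part of $S$ would bound a product region with $S'$. We can therefore push $T$ across the region while keeping it below $S$. Eventually $T$ lies below both surfaces, and so below their lower envelope. Joins are treated in the same way.
\end{proof}

The same argument shows that if $R\leq T\leq S$ then $T$ can be isotoped into $X(R,S)$.

\begin{lemma}\label{mslemma}
The vertices of $\ms(K)$ correspond to the $\tau$--orbits of those $S\in\Lambda$ with $S\leq\tau S$. Two vertices are adjacent exactly when they have representatives with $S<S'<\tau S$.
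\end{lemma}
\begin{proof}
A lift $R$ of a minimal genus Seifert surface satisfies $R<\tau R$, as $K$ is not fibred. Any element of $[R,\tau R]$ is again such a lift, because the interior of $X(R,\tau R)$ embeds in $M$. Every level surface lies between two translates of $R$, so Lemma \ref{walklemma} shows that every $S$ with $S\leq\tau S$ is such a lift. Surfaces with isotopic lifts are properly homotopic, and hence isotopic (\cite{Wa} Corollary 5.5). The description of adjacency follows.
\end{proof}

Write $R\lessdot S$, and call this a \textit{step}, if $R<S$ and nothing lies strictly between them. From now on a \textit{chain} is a sequence of consecutive steps.

\begin{definition}
Say $X(R,S)$ is \textit{built on} $Z$ if the closure of $X(R,S)\setminus Z$ is a product $F\times\intvl$ running from $R$ to $S$, where $F\subseteq R$ has essential boundary and contains a collar of $\partial R$. Set $Z^-=Z\cap R$ and $Z^+=Z\cap S$. The annuli $Z\cap(F\times\intvl)$ are the \textit{sutures}.

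A \textit{pocket} is a compact region $W\subset Y$ bounded by a torus, together with a slope on $\partial W$ that is essential in $Y$. We require that $W$ is not a solid torus in which the slope is longitudinal, and that every incompressible annulus in $W$ with boundary of this slope is $\partial$--parallel.

A submanifold of $Y$ \textit{lies over} a polygon $P$ if it is the union of a circle bundle over $P$ minus a disc around each puncture, and one pocket for each puncture, with the fibre as its slope. Here we thicken the corners of $P$ to arcs. If $X(R,S)$ is built on such a manifold $Z$, we also require that $Z^-$, $Z^+$ and the sutures lie over the lower sides, upper sides and corners respectively, and that no two annuli of $Z^-$ are parallel in $R$. If $P$ is an unpunctured quadrilateral, $Z$ is a \textit{saddle}. If $P$ is a once-punctured bigon, $Z$ is a \textit{cone}. The cores of $Z^-$ and $Z^+$ are its \textit{lower} and \textit{upper curves}.
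\end{definition}

No lower curve is parallel to $\partial R$. For a cone this follows from Proposition \ref{knotfacts}(a). For a saddle, the other lower curve would be homotopic to a longitude, and cutting $R$ along it would contradict Proposition \ref{knotfacts}(b). So in both cases every component of $F$ has negative Euler characteristic.

An annulus in $X(R,S)$ is \textit{returning} if it is incompressible, has both boundary curves on $R$ or both on $S$, and is not parallel into that surface. Let $A$ be such an annulus, with boundary on $R$. If the curves of $\partial A$ are not parallel in $R$, a neighbourhood of $A$ is a saddle. If they are parallel, $A$ and an annulus in $R$ bound a compact region. In either case, pushing $R$ across gives a level surface $T$ with $R<T\leq S$. We call this \textit{surgery} along $A$.

\begin{lemma}\label{steplemma}
\begin{enumerate}
\item[(a)] If $R\lessdot S$ then $X(R,S)$ is built on a manifold $G$, called the \emph{piece} of the step, with the following properties. If there is a returning annulus then $G$ is a saddle or a cone. Otherwise $G$ is \emph{rigid}: no component of $G^\pm$ is an annulus, and all product discs in $G$ and all incompressible annuli in $(G,G^-\cup G^+)$ are $\partial$--parallel. If $X(R,S)$ is also built on $Z$, then after an isotopy $Z$ is the union of $G$ and a product. In particular $G$ is unique up to isotopy.
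\item[(b)] If $X(R,S)$ is built on a saddle, a cone, or a copy of a rigid piece, then $R\lessdot S$ and this is its piece.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose there is a returning annulus, say on $R$. Surgery along it gives $S$. Thus $X(R,S)$ is built on a saddle, or on a region $W$ with torus boundary and two sutures. In the second case $W$ is a pocket, since an annulus showing otherwise would give a surface strictly between $R$ and $S$.

Suppose there is no returning annulus. Then the components of the characteristic submanifold of $(X(R,S),R\cup S)$ that meet $R\cup S$ form a product $F\times\intvl$ (\cite{JS}, \cite{Jo}). Let $G$ be the closure of its complement. No component of $G$ is a product, and product discs and annuli in $G$ are $\partial$--parallel. An annular component of $G^\pm$, together with the two sutures beside it, would give a returning annulus. So $G$ is rigid.

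In all three cases $G$ has no essential product disc, and every product annulus in $G$ is parallel to a suture. Hence any product in $X(R,S)$ can be isotoped to be a subproduct of $F\times\intvl$. This gives the last two statements.

(b) Call the given manifold $G$. As it is not a product, $R\neq S$. Suppose that $R<T<S$. Among all such surfaces choose $T$ to meet the sutures in as few curves as possible. These curves are cores of the sutures, and $T$ meets $F\times\intvl$ in copies of components of $F$, with at least one copy of each.

If $G$ is a saddle or a cone then $\chi(F)=\chi(T)$. There is therefore exactly one copy of each component, and $T\cap G$ consists of annuli. These lie over a matching of the cell. A cell has only two matchings, so $T$ is $R$ or $S$.

If $G$ is rigid then essential annuli can be isotoped off $G$, so $X(R,S)$ has no returning annulus. Suppose $T$ meets some suture more than once. The annulus between two neighbouring curves is a returning annulus on $T$. Surgery along it gives a surface that meets the sutures less, which must be $R$ or $S$. The reverse surgery then exhibits a returning annulus in $X(R,S)$, a contradiction. So $T$ meets each suture once. Now place $T\cap G$ in the step from which $G$ was copied, and extend it across the product part of that step. The result is a level surface, which is parallel to one end of the step. Hence $T\cap G$ is parallel to $G^-$ or $G^+$, and again $T$ is $R$ or $S$.
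\end{proof}

\begin{lemma}\label{twosteplemma}
Let $R\lessdot T$ and $R\lessdot T'$ be distinct steps, with pieces $G$ and $G'$, and let $U=T\vee T'$. Then $G^-$ and $G'^-$ can be made disjoint, and $X(R,U)$ is built on a manifold $Z$ of one of the following forms.
\begin{enumerate}
\item[(i)] $Z=G\sqcup G'$, and at least one of $G,G'$ is rigid.
\item[(ii)] $Z$ lies over one or two finite polygons, its lower curves are those of $G$ and $G'$, and $T,T'$ are given by two moves whose join is the top matching.
\end{enumerate}
\end{lemma}
\begin{proof}
Position $T$ and $T'$ to bound no product region. Since $T\wedge T'=R$, we may take $R$ to lie just below the level surface in their lower envelope. This divides $R$ into a part $B$ that runs along $T$ and a part $B'$ that runs along $T'$. So $X(R,T)$ is built on a manifold $Z_1$ with $Z_1^-\subseteq B'$, and $X(R,T')$ is built on a manifold $Z_2$ with $Z_2^-\subseteq B$. By Lemma \ref{steplemma}(a) we may take $G\subseteq Z_1$ and $G'\subseteq Z_2$. This makes $G^-$ and $G'^-$ disjoint.

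The interiors of $Z_1$ and $Z_2$ meet only in regions bounded by tori of the lower envelope. Such a torus is made of annuli from both $T$ and $T'$. As there are no product regions, these are returning annuli in $X(R,T')$ and $X(R,T)$ respectively. If either piece is rigid there are therefore no such tori, and (i) holds.

Now suppose neither piece is rigid. Take returning annuli $A,A'$ on $R$ that define $T,T'$ and lie in $X(R,U)$. We may assume that their boundaries are disjoint and that they meet in core curves. Add any annuli of $R$ that lie between parallel curves of $\partial A\cup\partial A'$, and let $N$ be a regular neighbourhood of the result in $X(R,U)$. Then $N$ is a circle bundle over a compact surface. Over any simple closed curve in this surface lies a closed surface, which bounds a compact region disjoint from $R$. So each component of the base is planar, and only one of its boundary curves meets $R$.

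Add to $N$ the regions bounded by the tori over the other boundary curves. If such a region is a solid torus with longitudinal fibre, extend the bundle over it. If it contains an essential annulus bounded by fibres, extend the bundle over this annulus, dividing the region in two. By Haken finiteness this process stops, and $N$ then lies over one or two polygons. Each matching gives a level surface in $[R,U]$, and each move gives a step. The steps to $T$ and $T'$ are moves. The surface given by their join lies above $T$ and $T'$, so it is $U$. Take $Z$ to be the part of $N$ below it.
\end{proof}

In case (i) there are two chains from $R$ to $U$ through $Z$, according to the order in which the pieces are crossed. In case (ii) there is one for each maximal sequence of moves. Replacing one of these by another, inside a longer chain, is an \textit{exchange}. Any two chains from $R$ to $S$ are related by exchanges. To see this, use induction on the greatest length of a chain from $R$ to $S$. If the two chains begin with $T\neq T'$, compare each with a chain that passes through $Z$ to $T\vee T'$.

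\section{The diagram of a knot}\label{diagramsection}

We will glue together one cell for each step of a chain, and show that the result does not depend on the chain. For this we need labels for the corners.

\begin{definition}
A \textit{mark} on a level surface is an isotopy class, either of oriented essential simple closed curves, or of subsurfaces with essential boundary and no annular components. Two marks \textit{cross} if they cannot be made disjoint.

A step $R\lessdot S$ with piece $G$ \textit{carries} a mark on $R$ if the mark can be isotoped into $F$. The product $F\times\intvl$ then takes it to a mark on $S$. A lower curve of $G$ has two positions in $F$, one on each side of its annulus. We use the position in which it is a component of $\partial F$ with the boundary orientation. Any other mark has at most one position in $F$. An unoriented curve \textit{passes} the step if it is carried and is not a lower curve.
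\end{definition}

Each step thus gives a bijection from some of the marks on $R$ to some of the marks on $S$. These bijections generate an equivalence relation, whose classes we call \textit{labels}. The same definitions apply to \textit{lifted} curve marks, that is, oriented curves together with a component of their preimage in the universal cover of $Y$.

\begin{lemma}\label{marklemma}
The result of carrying a mark from $R$ to $S$, and whether this is possible, do not depend on the chain used. A label has at most one representative on each level surface. If it has representatives on $S$ and $S'$, then both are carried from a representative on $S\wedge S'$. The same holds for lifted marks.
\end{lemma}
\begin{proof}
Two marks carried by a step cross before it if and only if they cross after it. In the situation of Lemma \ref{twosteplemma}, a mark is therefore carried along any one chain through $Z$ exactly when it can be isotoped off $Z^-$. This happens exactly when it is carried to both $T$ and $T'$. Its image is then read from the product part of $X(R,U)$. So exchanges have no effect, which proves the first statement.

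We have also shown that a mark carried to $T$ and $T'$ is carried to $T\vee T'$. By Newman's diamond lemma \cite{Ne}, applied in a bounded interval, a mark carried from $R$ to any $S$ and $S'$ is carried to $S\vee S'$. The same holds upside down. Hence equivalent marks on $S$ and $S'$ are carried to one mark on $S\vee S'$, and from one mark on $S\wedge S'$. Taking $S=S'$ gives uniqueness. The argument lifts without change.
\end{proof}

\begin{definition}
The \textit{trace} of a chain is formed as follows. For each saddle or cone take the cell over which it lies. Label each corner by the corresponding component of $\partial F$, with its boundary orientation. If an upper curve of one step passes the following steps until it becomes a lower curve, glue the two corresponding sides, matching the labels. For each rigid piece $G$ take a once-punctured bigon, glued to nothing, and label its two sides by $G^-$ and $G^+$.
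\end{definition}

By Lemma \ref{marklemma}, the corners of cells that have a given label are glued one after another into a single corner of the trace. Thus different corners have different labels. Different rigid pieces also have different labels, because $G^-$ is not carried by its own step.

\begin{lemma}\label{embedlemma}
The trace of a finite chain is a union of finite polygons. There is an embedded submanifold $N\subset Y$ lying over those that do not come from rigid pieces.
\end{lemma}
\begin{proof}
Work down the chain. Suppose that, on some surface, the curves that pass upwards until they become lower curves are disjoint. Those that also pass the step below can be moved into its product part simultaneously. They then continue downwards as product annuli, disjoint from each other and from the piece. By induction these annuli are disjoint throughout. Let $N$ be the union of the saddles and cones with thickened copies of the annuli that correspond to gluings.

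It remains to show that the cells are glued in the pattern of a forest. Over a cycle lies a closed surface $\Sigma\subset N$. The highest cell of the cycle is entered and left through lower sides, so it belongs to a saddle. Let $R$ be the bottom of that step. The part of $\Sigma$ above $R$ is a single annulus $A$. The compact region bounded by $\Sigma$ meets $R$ in a subsurface with boundary $\partial A$. This is not an annulus, since the lower curves of a saddle are not parallel. Replacing it by $A$ raises the Euler characteristic of $R$, which is impossible.
\end{proof}

\begin{lemma}\label{canonicallemma}
The traces of any two chains from $R$ to $S$ are canonically identified, up to isotopy.
\end{lemma}
\begin{proof}
An exchange of type (i) reorders two cells. An exchange of type (ii) cuts the polygons under $Z$ into cells in a different way. By Lemma \ref{marklemma}, neither affects the labels or the other gluings. So each exchange identifies two traces. We must check that a sequence of exchanges that returns to the original chain gives the identity.

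Let $\gamma$ be a path in a polygon $P$ from a corner $\kappa$ to a corner $\kappa'$, avoiding the punctures. Lifting $\gamma$ to $N$, and then to the universal cover, gives a bijection from the lifted labels over $\kappa$ to those over $\kappa'$. Call this the \textit{holonomy} of $\gamma$. The stabiliser of a lifted label is generated by the fibre, so the choice of lift to $N$ does not matter. Exchanges preserve holonomy, since both sets of pieces lie in $Z$.

The component of $N$ over $P$ is bounded by a torus and contains an essential curve. So either it is a solid torus or its boundary is incompressible in $Y$. In both cases it is $\pi_1$--injective. Hence so is the Seifert fibred manifold obtained by removing the pockets that are not solid tori. Two arcs with the same holonomy are therefore homotopic in the base orbifold of this manifold. If they are embedded, the usual innermost bigon argument in the universal cover of the orbifold shows that they are isotopic in $P$.

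A closed sequence of exchanges thus fixes every arc up to isotopy, and so is isotopic to the identity. The bigons of rigid pieces are identified by their labels.
\end{proof}

Let $\Delta$ be the direct limit of these traces over all intervals $[R,S]$. Any homeomorphism of $Y$ that preserves its orientation and its ends acts on $\Delta$. To compute $\Delta$, choose a chain $R_0\lessdot\cdots\lessdot R_m=\tau R_0$, where $R_0$ is a lift of a Seifert surface, and extend it periodically. Then $\Delta$ is the trace of $(R_i)_{i\in\Z}$, and has $m$ orbits of cells.

\begin{lemma}\label{fanlemma}
Every infinite component $P$ of $\Delta$ is a fan.
\end{lemma}
\begin{proof}
The stabiliser of $P$ is generated by $\tau^w$ for some $w\geq1$. As the cells of $P$ form a tree, $P/\tau^w$ is an annulus or a M\"obius band, possibly with punctures. Choose representatives of the curves of Lemma \ref{embedlemma} periodically on the surfaces $R_i$. This gives a manifold $\bar N\subset M$ lying over $P/\tau^w$. Since $\Sphere$ contains no Klein bottle, the base is an annulus.

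On each boundary torus of $\bar N$, the fibre is essential in $M$ and has linking number $0$ with $K$, while a section has linking number $\pm w$. So the torus is incompressible in $M$. On the side away from $K$ it bounds the exterior of a non-trivial knot, whose longitude is the fibre. One of these two exteriors contains $\bar N$. Applying Proposition \ref{knotfacts}(a) to it shows that $\bar N$ contains no pockets. Thus $P$ has no punctures.

Let $E$ be the other exterior, and $J$ its knot. Suppose that the boundary curve of $P/\tau^w$ under $\partial E$ contains a side, and hence a lower side $b$. Let $R\subset M$ be the Seifert surface at the bottom of the step that has $b$ as a lower curve. Push the annulus over $b$ slightly into $\bar N$. Now $R\cap\bar N$ consists of annuli, no two of which are parallel in $R$ because their labels differ. So $R\cap E$ has no annular components. Two of its boundary curves are oppositely oriented, so it has more than $w$ boundary curves. By Proposition \ref{knotfacts}(b), $-\chi(R\cap E)>w(2g(J)-1)$. Replace $R\cap E$ by $w$ parallel minimal genus Seifert surfaces for $J$, together with annuli parallel to $\partial E$. This lowers the genus of $R$, a contradiction.

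This boundary curve is therefore a single corner, which we call $\infty$. The other boundary curve does contain sides, because a quadrilateral has four different corners. So $P$ is a fan. We draw it with the later cells to the right.
\end{proof}

Given $S\in\Lambda$, take a bi-infinite chain through $S$ that agrees with $(R_i)$ outside a finite part. Shade the cells below $S$, together with thin collars of all lower sides. This defines a configuration $x(S)$, which by Lemma \ref{canonicallemma} does not depend on the chain. The map $x$ commutes with $\tau$ and takes steps to moves.

\begin{lemma}\label{orderlemma}
$S\leq S'$ if and only if $x(S)\leq x(S')$.
\end{lemma}
\begin{proof}
The map $x$ is strictly increasing. By Lemma \ref{twosteplemma}, $x(T\vee T')=x(T)\vee x(T')$ whenever $T$ and $T'$ are each one step above the same surface. Suppose $x(S)\leq x(S')$, and apply the diamond lemma to those $T\in[S\wedge S',S\vee S']$ with $x(T)\leq x(S')$. It shows that $S$ and $S'$ have a common upper bound in this set. So $x(S\vee S')\leq x(S')$, and $S\vee S'=S'$.
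\end{proof}

We now find the image of $x$. Say a side $s$ is \textit{present} on $S$ if $s\in x(S)$ and the label of a corner of $s$ has a representative on $S$. For a rigid piece, use the label of $s$ itself. By Lemma \ref{marklemma}, a lower side is present on $S$ exactly when its curve or subsurface can be followed down to $S$ from the step in which it is used. This holds in any chain through $S$, and similarly for upper sides. Call $(t,b)$ a \textit{crossing pair} if $t$ and $b$ are both present on some level surface, and cross there.

\begin{lemma}\label{crossinglemma}
Suppose $b\in x(S)$. Then $b$ is present on $S$ if and only if $t\in x(S)$ for every crossing pair $(t,b)$.
\end{lemma}
\begin{proof}
Suppose $b$ is present on $S$, and that $t$ crosses $b$ on $S'$. By Lemma \ref{marklemma}, $b$ is carried from $S\wedge S'$ to $S'$. If $t\notin x(S\wedge S')$, then $t$ is created by a step of a chain between these surfaces. This step carries $b$, so $t$ and $b$ are disjoint just after it. They remain disjoint up to $S'$, a contradiction. So $t\in x(S\wedge S')$, and $t\in x(S)$.

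Suppose $b$ is not present on $S$. In a chain above $S$, take the first step after which $b$ is present, and let $G$ be its piece. Then $b$ crosses $G^+$. If $G$ is rigid, let $t$ be its upper side. Otherwise let $t$ be an upper curve of $G$ that crosses $b$. This curve is not glued to a later cell, since whichever of $t$ and $b$ was used first, the other would have to be disjoint from it. So in both cases $t$ is a side of $\Delta$. Then $(t,b)$ is a crossing pair and $t\notin x(S)$.
\end{proof}

\begin{proposition}\label{imageprop}
The map $x$ is an isomorphism from $\Lambda$ to the ordered set of configurations that obey every crossing pair.
\end{proposition}
\begin{proof}
A lower side $b$ is present at the bottom of the step in which it is used. So if $(t,b)$ is a crossing pair, Lemma \ref{crossinglemma} shows that in any chain $t$ appears strictly before $b$ disappears. Thus every $x(S)$ obeys the crossing pairs, and the chain $(R_i)$ provides a clock for them.

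Let $y$ be a configuration that obeys the crossing pairs. Then $x(R_i)\leq y$ for some $i$. By Lemma \ref{freelemma}, it is enough to realise any free move from $x(S)$ to a configuration $z$. Each lower side of the cell of this move is either a glued side or a side of $\Delta$. In the first case it is represented by a curve on $S$. In the second it is present on $S$, by Lemma \ref{crossinglemma}.

Take a finite chain starting at $S$ that is long enough for its trace to contain the cell. If the cell belongs to a rigid piece $G$, extend $G$ down to $S$ by the product over $G^-$. Otherwise take the manifold $N$ of Lemma \ref{embedlemma}, extend it down to $S$ by annuli over the lower sides of the cell, and take the part lying over the cell. By Lemma \ref{steplemma}(b), in either case we obtain the piece of a step $S\lessdot T$. The cell of this step has the same labels as the given cell, and its sides have the same holonomy. So $x(T)=z$.
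\end{proof}

It remains to find the blocks. We use the following finiteness statement; compare the fundamental surfaces of \cite{JPW}.

\begin{lemma}\label{orbitlemma}
The group $\Phi$ generated by Dehn twists along tori in the interior of $M$ has finitely many orbits of vertices in $\ms(K)$.
\end{lemma}
\begin{proof}
Isotope a minimal genus Seifert surface $R$ to meet the JSJ tori minimally. Essential annuli on both sides of one curve of intersection would make two Seifert fibrations agree. So the number of curves is bounded in terms of $g$. A hyperbolic JSJ piece contains only finitely many essential surfaces of bounded Euler characteristic, up to isotopy (see \cite{Th} Corollary 8.8.6). In a Seifert fibred piece, $R$ is horizontal or vertical. If it is horizontal, it consists of fibres of a fibration over the circle. These are coherently oriented as $R$ has minimal genus, and so are determined by their homology class. If it is vertical, it lies over a bounded number of arcs in a planar orbifold, and there are finitely many possibilities up to twists along vertical tori. Finally, given the parts of $R$, there are finitely many ways to join them, up to twists along the JSJ tori.
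\end{proof}

\begin{theorem}\label{structuretheorem}
For any knot $K$ there is an admissible diagram $D$ with $\ms(K)\cong\cx(D)$.
\end{theorem}
\begin{proof}
By Lemma \ref{mslemma} and Proposition \ref{imageprop}, $\ms(K)$ is the complex of configurations $x\leq\tau x$ that obey the crossing pairs. Consider the equivalence relation on orbits of sides generated by adjacency and by crossing pairs. Its classes divide the orbits of polygons into blocks.

For given $t$ and $b$, the set $I$ of integers $j$ such that $(t,\tau^jb)$ is a crossing pair is bounded below, because there is a clock. If $I$ is non-empty, use its least element to define the arrows between the two orbits. When $x\leq\tau x$, obeying these implies obeying the other crossing pairs between these orbits.

We claim that $h_x(b)-h_x(t)$ is bounded on $\ms(K)$ whenever $t$ and $b$ lie in the same block. Lift each element of $\Phi$ to $Y$ so that it fixes $\partial Y$. Then $\Phi$ acts on $\Delta$, commuting with $\tau$ and preserving crossing pairs. A subgroup of finite index preserves each orbit of sides. If $\phi$ is in this subgroup then $\phi(s)=\tau^{n(s)}s$ for each side $s$, and $h_{\phi x}(s)=h_x(s)+n(s)$. Adjacent sides have the same value of $n$. (In a fan this uses that $\phi$ preserves the left and right ends.) If $I$ is non-empty then it is invariant under translation by $n(b)-n(t)$, so $n(b)=n(t)$. Hence $n$ is constant on each block, and $h_x(b)-h_x(t)$ is invariant under the subgroup. The claim now follows from Lemma \ref{orbitlemma}.

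For each remaining pair of orbits in the same block, add the orbit of an arrow $t\to\tau^jb$ with $j$ large. By the claim, this excludes no vertex. The clock shows that no arrow joins adjacent sides, and the states $x(R_i)$ show that the diagram is admissible.
\end{proof}

\section{A knot with prescribed $\ms$}\label{knotsection}

In this section we prove the other half of Theorem \ref{mainthm}. We need the existence of partial open books, in the following topological form. It is obtained by applying the cited theorem to any contact structure with convex boundary and dividing set $\Gamma$. Such a contact structure exists by \cite{El}.

\begin{proposition}[\cite{HKM} Theorem 1.1]\label{hkmprop}
Let $Z$ be a compact connected oriented $3$--manifold whose boundary is connected and is divided by a curve $\Gamma$ into two surfaces of equal Euler characteristic. Then there is a product sutured manifold in $Z$, meeting $\partial Z$ in product discs centred on $\Gamma$, whose complement is also a product sutured manifold.
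\end{proposition}

Fix an admissible diagram $D$, and a sequence of moves through states $x_i$ with $x_{i+m}=\tau x_i$. Thicken the corners of $\Delta$ to arcs (to a line, for $\infty$), and for the moment regard the punctures as marked points. Choose a function $\theta\colon\Delta\to\R$ with $\theta\circ\tau=\theta+m$ as follows. It is monotone along each corner, and $\theta^{-1}(i)$ consists of the arcs of $x_i$ that are not sides. A side of $\Delta$ in the cell between $x_{i-1}$ and $x_i$ has level $i-\frac34$ if it is lower and $i-\frac14$ if it is upper. At level $i-\frac12$ this cell contains either its marked point or one saddle point of $\theta$. There are no other critical points. Note that $\theta(t)<\theta(b)$ for each arrow $t\to b$.

We first build a knot for a single block $\Delta'\subseteq\Delta$.

\medskip\noindent\textit{A handlebody.}
Form $(\Delta'/\tau)\times\crcle$. Along the torus over each corner $\infty$ attach a solid torus, so that the circle factor bounds a meridian disc. The result $V_0$ is a union of solid tori, and $\theta$ gives a map $V_0\to\R/m\Z$ that is constant on these discs. Let $\eta$ be the link consisting of the circles over the marked points and the cores of the attached solid tori. We use the name of a side for the annulus over it.

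For each orbit of arrows $t\to b$ choose two short arcs $I_1,I_2$ in $\crcle$, with all these arcs disjoint. Join the square over $I_1$ in $t$ to the square over $I_2$ in $b$ by a \textit{box} $\intvl^2\times[\theta(t),\theta(b)]$. Do this orientably, and so that the circle directions of $t$ and $b$ correspond to different factors of $\intvl^2$.

The squares cut each upper side $t$ into rectangles. To each rectangle $\rho$ attach a \textit{tail} $\rho\times[\theta(t),\ell]$, where $\ell$ is a very large multiple of $m$. Over an edge of $\rho$ that borders a square, glue the tail first to the face of the box, then to the suture above that face, and then to the side of the next tail for as long as both tails last. All gluings respect $\theta$. Attach downward tails to the lower sides in the same way.

Call the result $Q$. The tails can be added a short length at a time, each length being a cube attached along a disc. So $Q$ is homeomorphic to $V_0$ with 1--handles attached. It is connected, because $\Delta'$ is a block. The interval factors define a flow on the boxes and tails, tangent to the sutures.

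\medskip\noindent\textit{Closing up in $\Sphere$.}
Cut $Q$ along $\theta=0$, and call its integer levels $F_0,\ldots,F_m$. They have equal Euler characteristics, and the rest of the boundary is $\partial F_0\times[0,m]$. We recover $Q$ by gluing a subsurface $E_m\subset F_m$ to a subsurface $E_0\subset F_0$. The remaining parts of $F_0$ and $F_m$ are the ends of the tails.

Let $C$ be a connected surface of large genus whose boundary consists of $\partial F_0$ and one more circle $K_0$. Set $R_i=F_i\cup C$. Attach $C\times[0,m]$ to $Q$, and collapse each interval over $K_0$ to a point. The result is again $V_0$ with 1--handles attached. Its boundary consists of the closures $H_0$ and $H_m$ of $R_0\setminus E_0$ and $R_m\setminus E_m$. These surfaces are connected, have equal Euler characteristics, and meet along $\partial E_0\cup K_0$.

Join each component of $\partial E_0$ to $K_0$ by one arc in $H_0$ and one in $H_m$, with the same endpoints. Choose the arcs in each surface to be disjoint. Arrange also that each arc in $H_0$ runs once over its own band of $C$, which all the other arcs in both surfaces avoid. Glue together neighbourhoods of corresponding arcs. This has the effect of attaching 2--handles, each of which cancels a 1--handle. We obtain a manifold $Q'$, still $V_0$ with 1--handles attached, on whose boundary the unglued parts of $H_0$ and $H_m$ meet in a single curve $\Gamma$.

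Embed $Q'$ in $\Sphere$ so that $\eta$ is an unlink, and so that the product structure gives each circle over a marked point the zero framing. Apply Proposition \ref{hkmprop} to the exterior of $Q'$, sliding the product discs along $\Gamma$ until they lie on $K_0$. The first product enlarges $C$. The second extends the gluing to a homeomorphism $R_m\to R_0$. Thus $R_0$ is now a Seifert surface for a link in $\Sphere$. Make this link a knot by plumbing on Hopf bands along arcs that avoid $E_0$. This changes only $C$ and the gluing map outside $E_m$.

\medskip\noindent\textit{Adding companions.}
Replace a neighbourhood of each component of $\eta$ by a trefoil exterior, exchanging meridians and longitudes. Since $\eta$ is an unlink, the ambient manifold is still $\Sphere$. Over each puncture we now have a trefoil exterior whose meridian is the fibre. It has no essential annulus of this slope, as the trefoil is prime. At each corner $\infty$ the level discs are replaced by fibre surfaces of the trefoil, and we extend the flow transversely to these.

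Do all of this for each block, and let $K$ be the connected sum of the resulting knots, formed by taking boundary connected sums of the surfaces $R_i$. Lift to the infinite cyclic cover $Y$ of its exterior. We obtain surfaces $R_i$ for $i\in\Z$, a submanifold $V$ lying over $\Delta$, and a flow outside the interior of $V$. No orbit passes from one summand to another, and the tails are longer than the boxes. Hence the following holds.
\begin{itemize}
\item[$(*)$] If an orbit runs from an upper side $t$ to a lower side $b$, then either it lies in the box of an arrow $t\to b$, or $\tau^kt\to b$ for some $k\geq1$.
\end{itemize}

\begin{lemma}\label{tracelemma}
The knot $K$ is not fibred, the $R_i$ form a periodic chain of level surfaces, and its trace is $\Delta$.
\end{lemma}
\begin{proof}
Consider the curves on $R_i$ that are cores of annuli of $R_i\cap V$, or that are obtained by flowing a side along its boxes and tails. Each side of such a curve leads, without crossing any of the others, either to $C$ or to a fibre surface of the trefoil. So the curves are essential, and no two of them are parallel.

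Thus $X(R_{i-1},R_i)$ is built on a saddle or a cone. These are taut sutured manifolds and are not products. By \cite{Ga1} Lemmas 3.5 and 3.12, $X(R_0,R_m)$ is taut. So $R_0$ has minimal genus and $K$ is not fibred. Lemma \ref{steplemma}(b) shows that $(R_i)$ is a chain.

Its cells are glued along the arcs of the $x_i$, as in $\Delta$. An upper side of $\Delta$ flows upwards until it first reaches a lower side through a box. There the two curves meet once, so the upper curve does not pass that step. Before then it is not parallel to any lower curve. Hence there are no further gluings.
\end{proof}

Say an oriented surface in $Y$, bounded by one core curve of $\partial Y$, is \textit{adapted} to a state $y$ if the following hold. It meets $V$ in the annuli over those arcs of $y$ that are not sides. The remainder of $V$ is below or above it according to the shading of $y$, ignoring the thin regions cut off by arcs parallel to sides. Elsewhere it is positively transverse to the flow.

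An adapted surface has no closed components. Indeed, through any point of it outside $V$ there is a path from one end of $Y$ to the other that crosses the surface only positively: follow the flow, and on meeting a side move across it to a suture. Two surfaces adapted to $y$ meet the same orbits, once each, and so are isotopic along the flow.

\begin{lemma}\label{adaptedlemma}
Every state $y$ has an adapted level surface $f(y)$, and $x(f(y))=y$.
\end{lemma}
\begin{proof}
The surface $R_i$ is adapted to $x_i$, and every state is reached from some $x_i$ by free moves through states. Consider such a move from $y$ to $z$, and suppose that $f(y)$ exists. If the move loses a side $b$, then $t\in y$ for every arrow $t\to b$, and so $\tau^{-k}t\in y$ for $k\geq1$. By $(*)$, the whole of $b$ flows down to $f(y)$ without meeting $V$. Take the part of $V$ over the cell, extend it down to $f(y)$ in this way, and push $f(y)$ across it. After a slight tilt the result is adapted to $z$. It is connected and has the same Euler characteristic, so it is a level surface. Moreover $f(y)\lessdot f(z)$.

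We must compare the corners of $V$ with the labels of Section \ref{diagramsection}. Let $\kappa$ be the corner between sides $b$ and $t$. Say $\kappa$ is \textit{exposed} in a state $y$ if $t'\in y$ for every arrow $t'\to b$, and $b'\in y$ for every arrow $t\to b'$. A corner $\infty$ is always exposed. If $\kappa$ is exposed, its suture determines a mark on $f(y)$. It does so directly if the arc of $y$ at $\kappa$ is not a side, and otherwise by flowing that side to $f(y)$, using $(*)$.

If $\kappa$ is exposed both before and after a free move, the step carries the first of these marks to the second. The states in which $\kappa$ is exposed are closed under meets, and include every state between two of them. They are therefore connected by free moves. They also include some $x_i$. So all these marks have the label that $\kappa$ has in the trace of $(R_i)$. The same argument applies to lifted marks.

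The corners of the cell of a free move are exposed before and after it. The step $f(y)\lessdot f(z)$ therefore has the same labels and holonomy as this cell. So $x(f(y))=y$ implies $x(f(z))=z$.
\end{proof}

\begin{theorem}\label{realisationtheorem}
$\ms(K)\cong\cx(D)$.
\end{theorem}
\begin{proof}
By Lemmas \ref{mslemma}, \ref{orderlemma} and \ref{adaptedlemma}, we need only show that $x(S)$ is a state of $D$ whenever $S\leq\tau S$. By Lemma \ref{walklemma}, $S$ is reached from some $R_i$ by steps $T\lessdot T'$ with $T'\leq\tau T$. Suppose that $y=x(T)$ is a state but that $x(T')$ does not obey an arrow $t\to b$. Then $t\notin y$, the side $b$ is present on $T$, and $b\notin\tau y$.

Join $y$ to $\tau y$ by free moves. Every side with an arrow to $b$ appears before $b$ is lost. Let $t_1\notin y$ be the last to appear, and let $y_1$ be the state just after it does. The corners of $t_1$ and $b$ are exposed in $y_1$, so both sides are present on $f(y_1)$. By $(*)$ the only orbits from $t_1$ to $b$ are those in the box, so the two curves meet exactly once. Thus $(t_1,b)$ is a crossing pair. As $b$ is present on $T$, Lemma \ref{crossinglemma} gives $t_1\in y$, a contradiction.
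\end{proof}

Theorems \ref{structuretheorem} and \ref{realisationtheorem} together prove Theorem \ref{mainthm}.

\section{Restrictions on $\ms$}\label{consequencesection}

Let $x$ be a state of an admissible diagram. The neighbours of its vertex correspond bijectively to the states strictly between $x$ and $\tau x$, and two neighbours are adjacent exactly when these states are comparable. The ranks of the polygons between $x$ and $\tau x$ add up to $m$, the number of orbits of cells. So $\cx(D)$ has dimension $m-1$.

\gapcor*
\begin{proof}
Let $x$ be a state, and set $m=d+1$. Suppose some polygon between $x$ and $\tau x$ has two punctures. A move shades at most one puncture, so some state $y\in[x,\tau x]$ separates them. Apply to $y$ the powers of a Dehn twist about a curve in this polygon that encloses the two punctures. The results are distinct, lie in $[x,\tau x]$, and contain the same sides as $y$. They are therefore states, and $x$ has infinitely many neighbours.

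Otherwise each of these polygons has at most one puncture. One of rank $k$ has $\binom{2k}{k}$ matchings if it is punctured \cite{Re}, and $\frac1{k+2}\binom{2k+2}{k+1}\leq\binom{2k}{k}$ if it is not \cite{Kr}. Since $\binom{2j}{j}\binom{2k}{k}\leq\binom{2j+2k}{j+k}$, the interval $[x,\tau x]$ has at most $\binom{2m}{m}$ elements, including its two ends. Equality is attained by one orbit of once-punctured $2m$--gons, with an arrow $t\to\tau b$ whenever $t$ and $b$ are sides of the same polygon.

If $d\geq1$ then $K$ has $m$ disjoint non-isotopic minimal genus Seifert surfaces, so $r\geq2^m$ by \cite{Ju}. Hence $\binom{2m}{m}<r^2$. If $d=0$ there is nothing to prove.
\end{proof}

\splitcor*
\begin{proof}
Take a diagram for $K$, and let $K_0,\ldots,K_n$ be the knots built from its blocks in Section \ref{knotsection}. Theorem \ref{realisationtheorem} gives the isomorphism. Within one block the arrows bound every difference $h_x(b)-h_x(t)$ from above, and $h_x(t)\leq h_x(b)$ for adjacent sides. So all differences of heights are bounded. Every state of the block therefore has a translate in one fixed interval $[x_0,\tau^kx_0]$, and Lemma \ref{walklemma} shows that $\ms(K_i)$ has finite diameter. The knots $K_i$ are not fibred. The homeomorphism now follows from the theorem of Banks \cite{Ba13} that $\ms(L\#L')$ is homeomorphic to $\ms(L)\times\ms(L')\times\R$ for non-split, non-fibred links $L$ and $L'$.
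\end{proof}

\treecor*
\begin{proof}
A single vertex occurs, so we must list the complexes with $m=2$. For each $\Delta$ we first find the graph formed by all configurations with $x\leq\tau x$. The arrows then cut out a subtree by bounding the functions $h_x(b)-h_x(t)$ from above. An orbit of fans in which $\tau^w$ translates by $2n$ contributes $n$ orbits of cells.

Suppose there are two orbits of polygons, each contributing one orbit of cells. By Lemma \ref{walklemma}, each has just one $\tau$--orbit of configurations with $x\leq\tau x$. So the graph is a line. If there are two blocks we obtain all of it, and if there is one we obtain an arbitrary finite path.

Suppose there is one orbit of finite polygons of rank 2. A configuration with $x\leq\tau x$ consists of top matchings, then $\ell\geq0$ copies of one intermediate matching $a$, and then bottom matchings. So the graph is a union of rays with a common endpoint, one for each $a$. For sides $t,b$ of the same polygon, $h_x(b)-h_x(t)$ equals $\ell$ if $a$ contains neither side, and is at most $0$ otherwise. A twice-punctured bigon gives countably many rays, all of which are cut at the same length. A hexagon gives three rays. Each is the only ray cut by some adjacent pair of sides, so their lengths can be chosen independently. A once-punctured quadrilateral gives four rays, since each $a$ contains exactly one side.

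Finally suppose there is one orbit of fans with $n=2$, and at first let $w=1$. Number the lower sides $b_j$ from left to right, and let $t_j$ lie between $b_j$ and $b_{j+1}$. Record a matching by the sets of two or more lower sides that lie in a common shaded region. The configurations $\{j\leq0\}$ and $\{j\leq1\}$ are adjacent. For each of them the region between $x$ and $\tau x$ is a hexagon, so each has valence three. From the first run the two rays
\[
\{j\leq0\},\{1,2\},\ldots,\{2\ell-1,2\ell\}\qquad\text{and}\qquad\{j\leq0\}\cup\{2,4,\ldots,2\ell\}.
\]
From the second run their translates by one place. Along these rays the region between $x$ and $\tau x$ is a pair of quadrilaterals, so the valence is two. The graph is connected by Lemma \ref{walklemma}, so this is all of it. For general $w$, a configuration with $x\leq\tau x$ is a sequence of $w$ such matchings lying in one simplex, and its heights are the sums of theirs. The effect is to subdivide each edge into $w$ edges. The functions
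\[
h_x(b_1)-h_x(t_0),\quad h_x(b_2)-h_x(t_0),\quad h_x(b_2)-h_x(t_1),\quad h_x(b_1)-h_x(t_1)
\]
then take the following values at distance $\ell$ along the four rays:
\[
(\ell,\ell,0,0),\quad(0,\ell,\ell,0),\quad(0,-w,\ell,w+\ell),\quad(\ell,-w,0,w+\ell).
\]

For both the punctured quadrilateral and the fan, the four rays can thus be ordered cyclically so that each function cuts two consecutive rays at the same length. If the subtree has four leaves, its legs have lengths $\min(a_i,a_{i+1})$ for $i\in\Z/4$, where the $a_i$ are arbitrary positive integers. The two shortest legs therefore have equal length. Conversely, if $p\leq q,r$ then $(a_i)=(p,q,\max(q,r),r)$ gives lengths $p,q,r,p$. Rotating this list places the two shortest legs at the same branch point or at different ones. The distance between the branch points is $0$ for the quadrilateral, and an arbitrary $w\geq1$ for the fan.
\end{proof}

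\begin{remark}\label{fanremark}
In this list only fans give two branch points. The tori in the proof of Lemma \ref{fanlemma} are incompressible, and they are not $\partial$--parallel because no lower curve is homotopic to the longitude of $K$. So the finite tree shaped like the letter H is the Kakimizu complex of a satellite knot, but not of any hyperbolic knot.
\end{remark}

\end{document}
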